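\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,enumerate}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\newtheorem{example}[thm]{Example}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\id}{\operatorname{id}}
\newcommand{\inte}{\operatorname{int}}
\newcommand{\Lip}{\operatorname{Lip}}
\newcommand{\cN}{\mathcal N}
\newcommand{\cS}{\mathcal S}
\newcommand{\cC}{\mathcal C}
\newcommand{\step}[1]{\smallskip\noindent\underline{#1}}

\title{Non-interpenetration of thin films derived by $\Gamma$-limits}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We compute the membrane $\Gamma$-limit of three-dimensional nonlinear elasticity when the bulk deformations are required to be homeomorphisms. For frame-indifferent energies with growth exponent $p>2$, the limit is the Le Dret--Raoult functional on the uniform closure of injective maps, and $+\infty$ elsewhere. The main ingredient is that a $W^{1,p}$ map from a planar domain into $\R^3$ which is a uniform limit of injective maps is a strong $W^{1,p}$ limit of smooth embeddings. This carries theorems of Bene\v sov\'a, Campbell, Hencl and Kru\v z\'ik from planar rods to films in space, and answers one of their questions. Both statements fail for $p\le 2$.
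\end{abstract}

\maketitle

\section{Introduction}

The equilibria of a hyperelastic body $\Omega\subset\R^n$ are found by minimizing the stored energy $\int_\Omega W(\nabla y)$, together with the potential of the loads. The density $W$ is frame-indifferent, and infinite on matrices with nonpositive determinant. Since two material points cannot be sent to the same place, the natural class of deformations is
\begin{equation}\label{A}
\mathcal A=\{y\in W^{1,p}(\Omega;\R^n):\ y\text{ is a homeomorphism},\ \det\nabla y>0\text{ a.e.}\}.
\end{equation}
Here and below, a homeomorphism is understood to be onto its image.

A thin body is usually replaced by a lower-dimensional model, obtained as a $\Gamma$-limit. Injectivity does not survive this limit, because a sheet can be folded onto itself. A sheet still should not pass through itself, and one would like to derive the exact form of this restriction from \eqref{A}.

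Bene\v sov\'a, Campbell, Hencl and Kru\v z\'ik \cite{BCHK} did so for $n=2$, that is, for rods in the plane. Their limit energy is finite precisely on the closure of injective curves, and the key to their proof is that the weak and strong closures agree. They asked whether such a characterization holds for films in $\R^3$ \cite[Problem 3.6]{BCHK}.

We treat $n=3$. We show that for $p>2$ the uniform, weak and strong closures of embedded surfaces coincide in $W^{1,p}$, and we identify the $\Gamma$-limit. Besides the more complicated topology, there is a difficulty that has no counterpart for rods. The limit density is a quasiconvex envelope, and the test maps which define it may intersect themselves. We show that frame indifference allows one to replace them by embeddings.

For maps of the plane, the equality of weak and strong closures is due to Iwaniec and Onninen \cite{IO} and to De Philippis and Pratelli \cite{DPP}. A recent preprint \cite{OAI} proves that Sobolev homeomorphisms of three-dimensional domains are strong limits of diffeomorphisms. That result concerns maps which are already injective, and we do not use it. Our proof does share part of its outline: the target is reduced to a two-dimensional complex by means of a convex potential, level sets are put in normal position, and strong convergence follows from a sharp energy bound.

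Section \ref{sec:back} recalls the setting of dimension reduction, and Section \ref{sec:main} states the results. They are proved in Sections \ref{sec:gamma} and \ref{sec:closure}.

\section{Background on dimension reduction}\label{sec:back}

Let $\omega\subset\R^2$ be a bounded Lipschitz domain. We rescale the film $\omega\times(-h/2,h/2)$ to $\Omega=\omega\times(-1/2,1/2)$ and write $\nabla_hy=(\nabla'y\,|\,h^{-1}\partial_3y)$, where $\nabla'$ is the gradient in the first two variables. The energy per unit thickness is
\begin{equation}\label{Jh}
J_h(y)=\begin{cases}\int_\Omega W(\nabla_hy)\,dx&\text{if }y\in\mathcal A,\\ +\infty&\text{otherwise.}\end{cases}
\end{equation}
Let $\pi(y)=\int_{-1/2}^{1/2}y(\cdot,x_3)\,dx_3$. We use the notion of convergence of \cite{BCHK}.

\begin{definition}
The functionals $J_h$ \emph{$\pi$-$\Gamma$-converge} to $J$ if the following holds for every $y\in W^{1,p}(\omega;\R^3)$. Whenever $\pi(y_h)\to y$ in $L^p$ we have $\liminf J_h(y_h)\ge J(y)$, and for some such family $\limsup J_h(y_h)\le J(y)$.
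\end{definition}

For $A\in\R^{3\times2}$ put $W_0(A)=\inf_{\xi\in\R^3}W(A|\xi)$, and let $QW_0$ be the largest finite quasiconvex function below $W_0$. Without any constraint, Le Dret and Raoult \cite{LR} showed that the limit is $\int_\omega QW_0(\nabla y)$. The local constraint $\det\nabla y>0$ does not change this limit; see Ben Belgacem \cite{BB} and Anza Hafsa and Mandallena \cite{AM}, and \cite{NPP} for a recent version with Young measures.

Much less is known about the global constraint. Pantz \cite{Pa} proposed closures of embeddings as a model of self-contact. Olbermann and Runa \cite{OR} showed, in stiffer scaling regimes, that plates which cross themselves cannot arise from injective bulk deformations. Bresciani \cite{Br} obtained a $\Gamma$-limit in the nearly rigid linearized von K\'arm\'an regime. In the membrane regime we know of no earlier result for films.

\section{Main results and discussion}\label{sec:main}

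We assume that $W:\R^{3\times3}\to[0,+\infty]$ satisfies, for some $c>0$:
\begin{enumerate}[(W1)]
\item $W$ is finite and continuous on $\{\det F>0\}$, and $+\infty$ elsewhere;
\item $W(RF)=W(F)$ for all $R\in\mathrm{SO}(3)$;
\item $W(F)\ge c|F|^p-c^{-1}$ for all $F$, and $W(F)\le c^{-1}(1+|F|^p)$ if $\det F\ge1$.
\end{enumerate}
No restriction is placed on how fast $W$ grows as $\det F\to0$.

\begin{definition}\label{def:ni}
A map $y\in W^{1,p}(\omega;\R^3)$ is \emph{non-interpenetrative} if it is a uniform limit of continuous injective maps $\omega\to\R^3$.
\end{definition}

The definition in \cite{BCHK} also asks the approximating maps to be bounded in $W^{1,p}$. By Theorem \ref{thm:closure} this makes no difference for $p>2$.

\begin{thm}\label{thm:gamma}
Let $2<p<\infty$ and assume {\rm(W1)--(W3)}. Then the functionals \eqref{Jh} $\pi$-$\Gamma$-converge to
\[
J(y)=\begin{cases}\int_\omega QW_0(\nabla y)\,dx&\text{if $y$ is non-interpenetrative},\\ +\infty&\text{otherwise.}\end{cases}
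\]
\end{thm}

So global injectivity changes the domain of the membrane energy but not its density. The recovery sequences are built from the following result. By an embedding of $\bar\omega$ we mean one defined on a neighborhood of $\bar\omega$.

\begin{thm}\label{thm:closure}
Let $2<p<\infty$ and $y\in W^{1,p}(\omega;\R^3)$. The following are equivalent.
\begin{enumerate}[\rm(1)]
\item The map $y$ is non-interpenetrative.
\item The map $y$ is a weak limit in $W^{1,p}$ of homeomorphisms.
\item The map $y$ is a strong limit in $W^{1,p}$ of smooth embeddings of $\bar\omega$.
\end{enumerate}
The embeddings in {\rm(3)} can also be taken piecewise affine.
\end{thm}

In particular, every injective map in $W^{1,p}(\omega;\R^3)$, $p>2$, is a strong limit of smooth embeddings, however wild its image is. The range of $p$ cannot be enlarged in either theorem, as the next example shows. Its mechanism is the bubbling known from neo-Hookean elasticity \cite{CDL}.

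\begin{example}\label{ex}
Let $\bar\omega$ consist of a unit disc $D$, a square $R$ with coordinates $(s,t)\in[-1,1]^2$, and a band joining the side $t=-1$ of $R$ to an arc of $\partial D$. Put
\[
y(x)=(x,0)\ \text{ on }D,\qquad y(s,t)=(s|t|/4,\,0,\,t/2)\ \text{ on }R.
\]
Embed the band in a bi-Lipschitz way in the lower half-space, away from the other two pieces. The segment $s=0$ crosses $y(D)$ transversally, so $y$ is not a uniform limit of injective maps.

Define $y_\eps$ by two changes. On $R$, replace $|t|$ by $\max\{|t|,\eps\}$. On the disc of radius $\eps$ in $D$, use the inverse stereographic projection onto the part above $\{z_3=0\}$ of the unit sphere centered at $(0,0,\sqrt{1-\eps^2})$; it is the identity on the boundary circle. This bubble encloses the upper half of $y_\eps(R)$, so $y_\eps$ is a Lipschitz embedding. By conformality the maps $y_\eps$ are bounded in $W^{1,2}$, and they converge weakly to $y$.

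Thus (2) does not imply (1) for $1<p\le2$. Theorem \ref{thm:gamma} fails for these $p$ as well. Indeed, Theorem \ref{thm:closure} with exponent $3$ and Lemma \ref{lem:thick} below bound the upper $\Gamma$-limit at $y_\eps$ by $C(1+\|\nabla y_\eps\|_p^p)$, so it is finite at $y$.

For $p=2$, even (2) does not imply (3). Suppose that smooth embeddings $y_k$ converge to $y$ in $W^{1,2}$, and let $P(z)=(z_1,z_3)$. The Jacobians of $Py_k$ converge in $L^1$, so $|Py_k(D)|\to0$. Along a subsequence, $y_k\to y$ uniformly on almost every horizontal and vertical segment of $R$ and on almost every circle concentric with $D$. By Egorov's theorem the convergence is uniform on $S\times[-1,1]$, for a set $S$ of nearly full measure. By degree theory $Py_k(\{t>1/2\})$ contains a fixed disc, and the points with $s\notin S$ cover only a small part of it. Hence for large $k$ there is $x^+\in S\times(1/2,1)$ with $Py_k(x^+)\notin Py_k(D)$. In the same way we find such a point $x^-\in S\times(-1,-1/2)$.

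Join $x^+$ to $x^-$ by two vertical segments and a fixed horizontal segment of uniform convergence. Prolong the image of this path under $y_k$ by two rays in the direction $e_2$. The resulting curve misses $y_k(D)$. For large $k$ it is linked with the image of a fixed circle of uniform convergence near $\partial D$, a contradiction.
\end{example}

\begin{remark}
We do not identify the $\Gamma$-limit for $1<p\le2$, and we do not know whether (2) implies (3) for $p<2$. Frame indifference is not needed for rods, but we use it for the upper bound in Theorem \ref{thm:gamma}.
\end{remark}

\section{Proof of Theorem \ref{thm:gamma}}\label{sec:gamma}

In this section we take Theorem \ref{thm:closure} for granted. By (W2), $W(F)=\widehat W(F^TF)$ for $\det F>0$, where $\widehat W$ is continuous on the cone $\mathbb P$ of positive definite symmetric $3\times3$ matrices. Let $U'$ denote the upper left $2\times2$ block of $U\in\mathbb P$. Following Pipkin \cite{Pi}, put
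\[
W_1(A)=\inf\{\widehat W(U):\ U\in\mathbb P,\ U'>A^TA\}.
\]

\begin{lemma}\label{lem:W1}
The function $W_1$ is upper semicontinuous, $0\le W_1(A)\le C(1+|A|^p)$, and $W_1(A)\le W_1(B)$ if $A^TA\le B^TB$. Moreover $QW_1=QW_0$.
\end{lemma}

\begin{proof}
The constraint is open in $A$, and it is satisfied by $U=\operatorname{diag}(A^TA+I,1)$. This gives the first three claims. Testing with $U=F^TF+\eps I$, where $F=(A|\xi)$, gives $W_1\le W_0$.

It remains to show that a finite quasiconvex $g\le W_0$ satisfies $g\le W_1$. Let $U'-A^TA=b_1\otimes b_1+b_2\otimes b_2>0$, and let $n$ be a unit vector orthogonal to the range of $A$. Both matrices $B=A\pm n\otimes b_1$ satisfy $B^TB=A^TA+b_1\otimes b_1$, and by rank-one convexity one of them has $g(B)\ge g(A)$. Repeating this with $b_2$, we find $B$ with $B^TB=U'$ and $g(B)\ge g(A)$. This $B$ can be completed to a matrix $F$ with $F^TF=U$ and $\det F>0$. Hence $g(A)\le W_0(B)\le\widehat W(U)$.
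\end{proof}

A continuous map is \emph{monotone} if the preimage of each point is connected. Let $\mathbb D$ be the closed unit disc. We use two known results.
\begin{itemize}
\item (Petrunin and Stadler \cite{PS}.) Let $\psi:\mathbb D\to\mathbb D$ be continuous and equal to the identity on $\partial\mathbb D$. If for every closed convex set $Z$ each component of $\mathbb D\setminus\psi^{-1}(Z)$ meets $\partial\mathbb D$, then $\psi$ is monotone.
\item (Youngs \cite{Yo}.) A monotone map of the sphere onto itself is a uniform limit of homeomorphisms.
\end{itemize}

\begin{lemma}[Monotone test maps]\label{lem:test}
Let $A$ have rank two and let $\eps>0$. There is a monotone Lipschitz map $\psi:\mathbb D\to\mathbb D$, equal to the identity on $\partial\mathbb D$, such that
\[
\int_{\mathbb D}W_1(A\nabla\psi)\,dx\le|\mathbb D|\,(QW_0(A)+\eps).
\]
\end{lemma}

\begin{proof}
By Lemma \ref{lem:W1} and Dacorogna's formula \cite[Theorem 6.9]{Da}, there is a Lipschitz map $\varphi:\mathbb D\to\R^3$ with $\varphi=Ax$ on $\partial\mathbb D$ and $\int W_1(\nabla\varphi)\le|\mathbb D|(QW_0(A)+\eps)$. Consider the Lipschitz maps $\psi:\mathbb D\to\R^2$ which are the identity on $\partial\mathbb D$ and satisfy
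\[
(A\nabla\psi)^T(A\nabla\psi)\le\nabla\varphi^T\nabla\varphi\quad\text{a.e.}
\]
All of them obey the required inequality. They form a convex set which is compact for uniform convergence. It is nonempty, as one sees by projecting $\varphi$ orthogonally onto the range of $A$. Let $\psi$ be the unique minimizer of $\int|A\nabla\psi|^2$ in this set.

Suppose that $Z$ is closed and convex and that a component of $\mathbb D\setminus\psi^{-1}(Z)$ misses $\partial\mathbb D$. On this component, compose $\psi$ with the nearest point projection onto $Z$ for the norm $|A\cdot|$. We obtain a different admissible map with no greater energy, which is impossible. Taking $Z=\mathbb D$ shows that $\psi(\mathbb D)\subset\mathbb D$, and \cite{PS} shows that $\psi$ is monotone.
\end{proof}

Let $J^+(y)$ be the infimum of $\limsup J_h(y_h)$ over all families with $\pi(y_h)\to y$ in $L^p$. By a diagonal argument the infimum is attained and $J^+$ is lower semicontinuous in $L^p$. The next lemma holds for every $p>1$. For an earlier use of the Nash--Kuiper theorem for thin sheets, see \cite{CM}.

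\begin{lemma}[Thickening]\label{lem:thick}
If $y$ is a smooth embedding of $\bar\omega$, then $J^+(y)\le\int_\omega W_1(\nabla y)\,dx$.
\end{lemma}

\begin{proof}
Let $\omega_1$ be a smooth compact neighborhood of $\bar\omega$ on which $y$ is an embedding. We first find a smooth field $U:\omega_1\to\mathbb P$ with
\[
U'>\nabla y^T\nabla y,\qquad\int_\omega\widehat W(U)\le\int_\omega W_1(\nabla y)+\eps.
\]
Fix a constant $U_0$ satisfying the constraint everywhere. Using a countable dense subset of $\mathbb P$, choose finitely many disjoint compact sets $K_i$ covering nearly all of $\omega$, and constants $U_i$ which satisfy the constraint and are nearly optimal on $K_i$. The constraint is open and convex. So we may take $U=U_0+\sum\chi_i(U_i-U_0)$, with cutoff functions $\chi_i$ supported very close to $K_i$.

The embedding $y$ is strictly short for the metric $U'$. By the theorem of Nash and Kuiper \cite{Na,Ku}, arbitrarily close to $y$ there is a $C^1$ embedding $z:\omega_1\to\R^3$ with $\nabla z^T\nabla z=U'$. There is a unique continuous field $\xi$ such that $F=(\nabla z|\xi)$ satisfies $F^TF=U$ and $\det F>0$. Let $\tilde\xi$ be smooth and uniformly close to $\xi$.

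The map $z(x')+x_3\tilde\xi(x')$ is injective on the compact set $\omega_1\times\{0\}$ and has positive Jacobian there. It is therefore injective for small $|x_3|$. Thus $y_h=z+hx_3\tilde\xi$ belongs to $\mathcal A$ for small $h$. We have $\pi(y_h)=z$ and $J_h(y_h)\to\int_\omega W(\nabla z|\tilde\xi)$, which is as close to $\int_\omega\widehat W(U)$ as we wish. Now let $z\to y$ and $\eps\to0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:gamma}]
We begin with the lower bound. Let $\pi(y_h)\to y$ in $L^p$ and, along a subsequence, $J_h(y_h)\le C$. By (W3), $\|\nabla'y_h\|_p\le C$ and $\|\partial_3y_h\|_p\le Ch$. Hence $y_h\rightharpoonup y$ in $W^{1,p}(\Omega;\R^3)$. By Fubini's theorem there are heights $s_h$ such that the slices $y_h(\cdot,s_h)$ are bounded in $W^{1,p}(\omega;\R^3)$ and converge to $y$ in $L^p$. They are injective, and they converge uniformly because $p>2$. So $y$ is non-interpenetrative.

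The function $(A|\xi)\mapsto QW_0(A)$ is quasiconvex and nonnegative, has $p$-growth, and lies below $W$. Weak lower semicontinuity \cite{AF} gives $\liminf J_h(y_h)\ge J(y)$.

We turn to the upper bound. By Theorem \ref{thm:closure}, Lemma \ref{lem:thick}, and the upper semicontinuity and growth of $W_1$,
\begin{equation}\label{W1bound}
J^+(y)\le\int_\omega W_1(\nabla y)\,dx\quad\text{for every non-interpenetrative }y.
\end{equation}
Let $y$ be a piecewise affine embedding of $\bar\omega$. Cover nearly all of $\omega$ by finitely many small disjoint discs on which $y$ is affine. Let $\psi$ be a rescaled map from Lemma \ref{lem:test} on each disc, and the identity elsewhere. We can arrange that $|\psi-\id|<\eps$ and
\[
\int_\omega W_1(\nabla(y\circ\psi))\le\int_\omega QW_0(\nabla y)+\eps .
\]
The map $\psi$ is monotone, so $y\circ\psi$ is non-interpenetrative by Youngs' theorem. Applying \eqref{W1bound} to it and letting $\eps\to0$, we get $J^+(y)\le J(y)$.

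Finally, $y\mapsto\int QW_0(\nabla y)$ is strongly continuous on $W^{1,p}$. By Theorem \ref{thm:closure}, the inequality $J^+\le J$ extends to all non-interpenetrative maps.
\end{proof}

\section{Proof of Theorem \ref{thm:closure}}\label{sec:closure}

It is convenient to work without boundary. Let $M$ be a closed connected orientable surface glued from finitely many Euclidean triangles, and let $p>2$. We write PL for piecewise affine. We use freely the standard PL topology of dimensions two and three \cite{Mo,RS}: general position, collars, the Schoenflies theorems, and the approximation of homeomorphisms by PL ones. Let $\cN$ and $\cS$ be the closures of the set of PL embeddings $M\to\R^3$ in the uniform norm and in the $W^{1,p}$ norm, respectively.

\vspace{1ex}
\noindent{\bf Theorem \ref{thm:closure} (closed surfaces).} {\it We have $\cN\cap W^{1,p}(M;\R^3)=\cS$.}
\vspace{1ex}

Here is the idea. An embedding uniformly close to $y$ may contain folds and knotted, nested tubes, and we never estimate its derivative. We use it only to learn how the parts of the surface are arranged. First we push $y$ onto a two-dimensional complex and make it affine over the open triangles (Proposition \ref{prop:red}). The rest of the surface is then mapped into a graph. It is described by the preimages of finitely many points of the graph, which form a system of curves in $M$. We simplify these curves by surgery on the embedding, and then spread them evenly over the domain (Proposition \ref{prop:app}).

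We use the following facts about maps $y\in W^{1,p}(M;\R^3)$. Matrix norms are Euclidean.
\begin{enumerate}[(F1)]
\item The map $y$ is continuous and differentiable a.e., and the area formula holds \cite{MM}. In particular null sets have $\mathcal H^2$-null images, and $\mathcal H^2(y(M))<\infty$.
\item If $y_k\to y$ uniformly and $\limsup\|\nabla y_k\|_p\le\|\nabla y\|_p$, then $y_k\to y$ in $W^{1,p}$, by uniform convexity.
\item If $\Theta$ is continuous, and $C^1$ on each closed piece of a locally finite polyhedral partition, then $y\mapsto\Theta\circ y$ is continuous in $W^{1,p}$. Indeed, for a.e.\ $x$ the range of $\nabla y(x)$ is tangent to the open face containing $y(x)$, so the chain rule holds with any piece containing $y(x)$. Dominated convergence then applies along subsequences.
\end{enumerate}
The last two facts also hold for curves. We call a PL map $\Theta:\R^3\to\R^3$ a \emph{collapse} if $(1-s)\Theta+s\id$ is a homeomorphism for $0<s\le1$. By (F3), composition with a collapse preserves $\cS$.

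At an intermediate stage we must allow the embeddings to misbehave on small discs.

\begin{definition}
Let $\cC$ be a finite family of compact subsets of $\R^3$. A continuous map $u:M\to\R^3$ belongs to $\cN(\cC)$ if for every $\eps>0$ there are a PL embedding $f$ and finitely many disjoint \emph{exceptional discs} of diameter less than $\eps$, such that $|f-u|<\eps$ outside the discs and $f$ maps each disc into the $\eps$-neighborhood of a member of $\cC$.
\end{definition}

By a small reparametrization, the exceptional discs can be shrunk and moved off any given finite graph in $M$. If $\Theta$ is a locally uniform limit of homeomorphisms of $\R^3$, then composition with $\Theta$ preserves $\cN$ and maps $\cN(\cC)$ into $\cN(\Theta(\cC))$. The same applies to a map of a two-dimensional subcomplex of a triangulation of $\R^3$, if on each triangle it is a uniform limit of homeomorphisms fixing the boundary. Such a map extends to $\R^3$ by coning.

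We also need an explicit handle decomposition. Let $L$ be a triangulation of $\R^3$ and $0<\eps\le1/2$. Given a point with barycentric coordinates $\lambda=(\lambda_w)$, define $\kappa$ by $\sum_w\min\{\lambda_w,\kappa\}=\eps$. Put
\[
\nu_w=\eps^{-1}\min\{\lambda_w,\kappa\},\qquad\lambda=(1-\eps)\mu+\eps\nu,\qquad\Phi_\eps(\lambda)=\mu .
\]
On each simplex, in barycentric coordinates, $\Phi_\eps(\lambda)$ is the point of the simplex nearest to $\lambda/(1-\eps)$. Hence $\Phi_\eps$ is a collapse, preserves all simplices, and is locally Lipschitz uniformly in $\eps$.

For a simplex $\tau$ let $\tau^*=\{\nu:\nu_w=\max\nu\text{ for all vertices $w$ of }\tau\}$. This is the dual cell of $\tau$, a PL ball of dimension $3-\dim\tau$. The \emph{handles} $H_\tau=(1-\eps)\tau+\eps\tau^*$ tile $\R^3$. The coordinates $(\mu,\nu)$ identify $H_\tau$ with $\tau\times\tau^*$, and $\Phi_\eps$ with the projection onto $\tau$. The handle $H_\tau$ misses every subcomplex not containing $\tau$. The set $H_\tau\cap\tau$ is a copy of $\tau$ shrunk by the factor $1-\eps$ about its barycenter, and $\Phi_\eps$ is a homothety there. These copies exhaust the interior of $\tau$, so by dominated convergence
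\begin{equation}\label{Phi}
\Phi_\eps\circ y\to y\quad\text{in }W^{1,p}\text{ as }\eps\to0 .
\end{equation}

We now prove three lemmas. The first lets us squeeze a set of small measure into a set of codimension one, by a $1$-Lipschitz map close to the identity. For planar constructions of this type see \cite{ACP}. Proximal maps of convex functions were used by G\'asp\'ar \cite{Ga} to solve Laczkovich's problem in all dimensions, and a convex potential appears in \cite{OAI}. We include a short proof of the version we need.

\begin{lemma}\label{lem:convex}
For each $d$ there is $c_d>0$ with the following property. If $E\subset\R^d$ is compact and $|E|<c_d\eps^d$, there is a maximum $\varphi$ of finitely many affine functions such that $|\nabla\varphi|\le\eps$ and $z+\nabla\varphi(z)\notin E$ whenever $\varphi$ is differentiable at $z$.
\end{lemma}

\begin{proof}
Let $B=\{b\in\delta\mathbb Z^d:|b|\le\eps\}$. Choose $R$ so that $|b\cdot z|<R$ for $b\in B$ and for all $z$ within distance $\eps$ of $E$. For $c\in[-2R,0]^B$ put $l_b(z)=b\cdot z+c_b$ and $\varphi_c=\max\{-R,\max_bl_b\}$. Call $c$ admissible if, for every $b$, there is no point of $E-b$ at which $l_b$ is strictly larger than all the other functions in this maximum. The admissible vectors form a compact set containing $c\equiv-2R$. Take one that maximizes $\sum c_b$.

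If $c_b<0$, there is $z_b\in E-b$ with $l_b(z_b)=\varphi_c(z_b)$. Otherwise we could increase $c_b$ slightly, which does not harm the conditions for the other indices. Then $b$ is a subgradient of $\varphi_c$ at $z_b$. For two such indices it follows that
\[
\bigl((z_b+b)-(z_{b'}+b')\bigr)\cdot(b-b')\ge|b-b'|^2,
\]
so the points $z_b+b\in E$ are $\delta$-separated. If all $c_b$ were negative, the $\delta$-neighborhood of $E$ would contain $\#B$ disjoint balls of radius $\delta/2$. As $\delta\to0$ their total volume tends to $c_d\eps^d$, which defines $c_d$. For small $\delta$ this is impossible, so some $c_b$ vanishes. Then $\varphi=\max_bl_b$ exceeds $-R$ within distance $\eps$ of $E$, and admissibility gives the claim.
\end{proof}

Let $Q\subset\R^2$ be a convex polygon with $0$ in its interior. Write points of $\R^2$ as $\rho\xi$, with $\rho\ge0$ and $\xi\in\partial Q$. We call $\rho$ the \emph{radius} and $\xi$ the \emph{angle}, and measure angles by arc length. For points of $\R^2\times\R$ these words refer to the first factor.

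\begin{lemma}[Flattening]\label{lem:flat}
Let $1<a<2$, let $I$ be an open interval, and let $f:M\to\R^3$ be a PL embedding. Let $D_1,\dots,D_m\subset M$ be disjoint discs, PL identified with $b_jQ$, where $b_j>a$. Assume that:
\begin{enumerate}[\rm(i)]
\item $f(D_j)\subset\R^2\times I$, and the rest of $f(M)$ misses $aQ\times\bar I$;
\item on $D_j$ the radii of $f(x)$ and $x$ differ by less than $\min\{a-1,b_j-a\}$;
\item on $\partial D_j$ their angles differ by less than $\eps$, where $\eps$ is small in terms of $Q$ and $a$.
\end{enumerate}
Then $f$ can be changed in the interiors of the $D_j$ to a PL embedding $f'$ with the following properties. On $Q\subset D_j$ we have $f'(x)=(x,c_j)$ with $c_j\in I$. The set $D_j\setminus Q$ is mapped into $(f(D_j)\cup(aQ\times I))\setminus(Q\times\R)$. On this set the angles of $f'(x)$ and $x$ differ by at most $C\eps$, except on finitely many disjoint interior discs, which can be made arbitrarily small.
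\end{lemma}

\begin{proof}
Decreasing $a$ slightly, we may assume that $f$ is transverse to the annulus $A=\partial(aQ)\times I$. Consider the outermost circles of $f^{-1}(A)$ in $D_j$. The part of $D_j$ outside them is mapped outside the cylinder $aQ\times I$, while $Q$ is mapped inside. So exactly one of the circles encloses $Q$. By (ii), $f(D_j\setminus Q)$ misses the axis of the cylinder. Hence the image of this circle winds once around $A$, and the images of the others bound discs in $A$.

We span all these disjoint circles by disjoint discs in the cylinder. For the inessential circles, push the discs they bound in $A$ slightly inward, the inner ones less deeply. For the essential circles, first move radially inward past those discs. Next follow an isotopy of the annulus which makes the circles horizontal, and finish with horizontal discs containing $Q\times\{c_j\}$. Use the new discs in place of the old ones, parametrized so that $f'(x)=(x,c_j)$ on $Q$. This gives all the assertions except the last.

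Choose points $\xi_i\in\partial Q$ in general position, with consecutive distances between $3\eps$ and $4\eps$. In the annulus $D_j\setminus\inte Q$, the set where $f'$ has angle $\xi_i$ is a compact $1$-manifold with exactly one end on $\partial Q$. It therefore contains an arc from $\xi_i$ to a point of $\partial D_j$, whose angle is within $\eps$ of $\xi_i$. Reparametrize the annulus, keeping its boundary fixed, so that these arcs become straight segments. They cut the annulus into cells of angular width at most $C\eps$. The required estimate holds on the boundary of each cell, and hence on a thin collar of that boundary. Reparametrize each cell so that the complement of the collar is a small disc.
\end{proof}

The third lemma removes zigzags of tubes. Its proof is a form of Stallings' folding of graphs \cite{St}.

\begin{lemma}[Refilling]\label{lem:fill}
Let $Z=[-1,1]\times B$, where $B$ is a PL disc. Let $\Sigma$ be a compact properly embedded PL surface in $Z$ which meets the lateral boundary in finitely many segments $[-1,1]\times\{\mathrm{point}\}$. Assume that each component of $\Sigma$ is planar, has nonempty boundary, and contains none or two of these segments. Then there is a proper PL embedding $\Sigma\to Z$, equal to the identity on $\partial\Sigma$, with the following property. Each component which meets both ends of $Z$ meets $\{0\}\times B$ transversally in a single circle or arc, and the other components miss $\{0\}\times B$.
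\end{lemma}

\begin{proof}
Each component of $\Sigma$ separates $Z$. So there is a tree $T$ whose vertices are the regions of $Z\setminus\Sigma$ and whose edges are the components of $\Sigma$. The curves and regions on $\partial Z$ are labelled by edges and vertices of $T$. The labelling is \emph{consistent}: the regions on the two sides of a curve are labelled by the two ends of its edge.

We first extend the labelled pattern to the middle disc $\{0\}\times B$. The labels occurring on the lower half of $\partial Z$ form a subtree $T^-$, and those on the upper half form a subtree $T^+$. The edges of the subtree $T^-\cap T^+$ are the components meeting both ends. The boundary of the middle disc describes a closed walk in this subtree which crosses each edge twice or not at all. Since $T$ is a tree, the pairs of crossing points are not interleaved. Join them by disjoint arcs; the resulting regions are labelled consistently. Add the remaining edges of $T^-\cap T^+$ one at a time, as leaves. For each, draw a small circle in a region labelled by the vertex already present, and label its inside by the new vertex.

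Each half of $Z$ is now a ball with a consistently labelled system of circles on its boundary. Span the circles by disjoint discs, and extend the labels. Whenever two surfaces with the same label border the same region, join them by a thin tube in that region. The two regions on their far sides have the same label, and they merge. So the labelling stays consistent and the surfaces stay planar. When no such move remains, the labelling is a locally injective map from the dual tree of the surfaces into $T$. It is therefore injective, and there is one connected surface for each label that occurs.

Glue the two halves. For each component $S$ of $\Sigma$ we obtain a connected planar surface with boundary $\partial S$ which meets the middle disc as required. The labels coorient the two surfaces in the same way along $\partial S$. Hence the identity of $\partial S$ extends to a PL homeomorphism between them.
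\end{proof}

\begin{definition}
A map $u\in W^{1,p}(M;\R^3)$ is \emph{$\eta$-sheeted} if there are a triangulation $L$ of $\R^3$ of mesh less than $\eta$, and a finite two-dimensional subcomplex $K\supset u(M)$ with $1$-skeleton $G$, such that:
\begin{enumerate}[(a)]
\item the preimage of each open triangle of $K$ is a finite disjoint union of open triangles, each mapped affinely onto it;
\item $u\in\cN(\cC)$ for a finite family $\cC$ of compact subsets of $G$ of diameter less than $\eta$.
\end{enumerate}
\end{definition}

\begin{prop}\label{prop:red}
For $y\in\cN\cap W^{1,p}$ and $\eta>0$ there is an $\eta$-sheeted map $u$ with $\|u-y\|_{W^{1,p}}<\eta$.
\end{prop}

\begin{proof}
\step{Step 1 - Reduction to a complex.} By (F1), $E=y(M)$ has measure zero. Take $\varphi$ from Lemma \ref{lem:convex} and let $\Psi=(\id+\partial\varphi)^{-1}$. This map is $1$-Lipschitz and moves points by at most $\eps$. It is a monotone operator, so it is the limit of the homeomorphisms $(1-s)\Psi+s\id$. It sends $E$ into the set where $\varphi$ is not differentiable, which lies in finitely many planes. By (F2), $\Psi\circ y\to y$ in $W^{1,p}$ as $\eps\to0$. So we may assume that $y(M)$ lies in a finite two-dimensional subcomplex $K_0$ of a triangulation of $\R^3$.

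\step{Step 2 - Affine sheets over most of the complex.} Let $\theta>0$ be small. We construct a map $y_\theta:M\to K_0$ and finitely many disjoint closed squares $q$ of diameter less than $\theta$, inside the open triangles of $K_0$, such that:
\begin{itemize}
\item $y_\theta\to y$ in $W^{1,p}$ as $\theta\to0$;
\item the area of $K_0$ not covered by the squares tends to $0$;
\item $y_\theta^{-1}(\inte q)$ is a finite disjoint union of open parallelograms, each mapped affinely onto $\inte q$;
\item $y_\theta\in\cN(\{\partial q\})$.
\end{itemize}

By (F1), almost every point $\zeta$ of a triangle has finitely many preimages $x_1,\dots,x_m$. Moreover, each $x_j$ is interior to a triangle of $M$, is a Lebesgue point of $\nabla y$, and is a point of differentiability whose derivative $A_j$ is invertible as a map into the plane of the triangle. Put $Q=[-1,1]^2$ and
\[
y_j(x)=r^{-1}\bigl(y(x_j+rA_j^{-1}x)-\zeta\bigr).
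\]
As $r\to0$, $y_j\to\id$ in $W^{1,p}(2Q)$ and uniformly. For small $r$ these $m$ charts contain the whole preimage of $\zeta+\frac32rQ$. We work in the rescaled coordinates, with $r$ so small that $|y_j-\id|<\theta/10$.

By Fubini's theorem and (F3), we can choose $b_j\in(1+2\theta,1+3\theta)$ so that the maps $t_j(\xi)=$ angle of $y_j(b_j\xi)$ tend to the identity in $W^{1,p}(\partial Q)$ as $r\to0$. Let $B\subset\partial Q$ be the set of points having more than one preimage under some $t_j$. Each $t_j$ is onto and its length tends to that of $\partial Q$, so $|B|\to0$. Let $\phi$ be the monotone degree one map of $\partial Q$ which fixes a base point and has zero derivative on $B$ and constant derivative off $B$. If $t_j$ goes backwards across an interval, that interval lies in $B$. Hence $\alpha_j=\phi\circ t_j$ is monotone. For small $r$ we have $\Lip\phi\le2$ and $\|\alpha_j'\|_p\le C$, and both $\phi$ and $\alpha_j$ are within $\theta$ of the identity.

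We define three maps, all of them uniform limits of homeomorphisms. Interpolation is linear in the radius.
\begin{itemize}
\item $\Pi_1$ preserves radii. It acts on angles by $\phi$ for $\rho\le1+4\theta$, by the identity for $\rho\ge1+5\theta$, and by interpolation in between.
\item $\Pi_2$ preserves angles. It fixes the radii $\rho\le1$ and $\rho\ge1+5\theta$, sends $[1,1+4\theta]$ to $1$, and interpolates in between.
\item $\psi_j:b_jQ\to b_jQ$ preserves radii. It acts on angles by the identity for $\rho\le1$, by $\alpha_j$ for $\rho=b_j$, and by interpolation in between.
\end{itemize}
Put $y_\theta=\Pi_2\circ\psi_j$ on the disc $b_jQ$ of the $j$-th chart, and $y_\theta=\Pi_2\circ\Pi_1\circ y$ elsewhere. The two formulas agree on $\partial(b_jQ)$. In each chart $y_\theta=\id$ on $Q$, and no other point is mapped into $\inte Q$. Outside the sets $(1+6\theta)Q$ we have $y_\theta=y$.

The Lipschitz constants of $\Pi_1$ and $\Pi_2$ are bounded by an absolute constant, and $|\nabla\psi_j|\le C(1+|\alpha_j'|)$. For small $r$, therefore,
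\[
\int_{(1+6\theta)Q}|\nabla y_\theta-\nabla y_j|^p\le C\theta .
\]
In the original coordinates, this error is at most $C\theta$ times the integral of $|\nabla y|^p$ over the parallelogram corresponding to $Q$. By Vitali's theorem, finitely many disjoint small squares $\zeta+r(1+7\theta)Q$ of this kind cover all of $K_0$ except for area $\theta$. Make the construction in each of them, and put $q=\zeta+rQ$. The first three properties follow.

For the fourth, take a PL embedding $f$ very close to $\Pi_1\circ y\in\cN$, and PL homeomorphisms $\tilde\psi_j$ of $b_jQ$ very close to $\psi_j$. Use $\tilde\psi_j$ to identify the $j$-th disc with $b_jQ$. On its boundary the angle of $f$ is close to $\alpha_j$, and hence to the angle of $\tilde\psi_j$. So Lemma \ref{lem:flat} applies with $a=1+\theta$ and a very short interval $I$ around $0$. The new embedding $f'$ maps the annuli $b_jQ\setminus Q$ to radii in $[1,1+4\theta]$. Thus $\Pi_2\circ f'$ maps them close to $\partial q$, and it is close to $y_\theta$ outside the small discs of the lemma. It remains to replace $\Pi_2$ by a nearby PL homeomorphism.

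\step{Step 3 - Collapsing the remainder.} By \eqref{Phi}, fix $\Phi=\Phi_\eps$, for the triangulation of Step 1, so that $\Phi\circ y$ is close to $y$. For each triangle $\sigma$ of $K_0$ fix a smooth function $0\le\chi\le1$, compactly supported in $\inte\sigma$, with $\chi=1$ on $\sigma_\eps=H_\sigma\cap\sigma$.

Apply Lemma \ref{lem:convex} in the plane of $\sigma$ to $E=\sigma\setminus\bigcup\inte q$. We get $\varphi$ with $|\nabla\varphi|\le\beta$, where $\beta\to0$ as $\theta\to0$. Let $\varphi_s$ be mollifications of $\varphi$ and put $R_s=\id+\chi\nabla\varphi_s$. By convexity,
\[
(R_s(z)-R_s(z'))\cdot(z-z')\ge(1-\beta\Lip\chi)|z-z'|^2 .
\]
So for small $\theta$ the $R_s$ are homeomorphisms of $\sigma$ fixing its boundary. A subsequence of their inverses converges to a map $T$ with $\Lip T\le(1-\beta\Lip\chi)^{-1}$ and $|T-\id|\le\beta$.

The regions where $\varphi$ is affine divide $\inte\sigma_\eps$ into open convex polygons $P$. Since $\nabla\varphi_s=\nabla\varphi$ on compact subsets of $P$ for small $s$, the set $T^{-1}(P)$ is the translate $P+\nabla\varphi|_P$, and $T$ is a translation on it. This translate misses $E$, so it lies inside one of the squares $q$.

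Put $u=\Phi\circ T\circ y_\theta$. By (F2), $T\circ y_\theta\to y$ in $W^{1,p}$, so $u\to\Phi\circ y$ by (F3). The polygons $\Phi(P)$ tile the triangles of $K_0$, and over each of them $u$ consists of finitely many affine sheets. The sets $\Phi(T(\partial q))$ miss these open polygons, and their diameters tend to $0$ with $\theta$. Choose a fine triangulation $L$ subdividing the polygons. Then $u$ is $\eta$-sheeted for small $\theta$.
\end{proof}

\begin{prop}\label{prop:app}
If $u$ is $\eta$-sheeted, there is $g\in\cS$ with $\|g-u\|_\infty\le C\eta$ and $\|\nabla g\|_p\le\|\nabla u\|_p+2\eta$. The constant $C$ is absolute.
\end{prop}

\begin{proof}
By \eqref{Phi}, fix $\Phi=\Phi_\eps$, for the triangulation $L$, so that $v=\Phi\circ u$ satisfies $\|v-u\|_{W^{1,p}}<\eta$. For each triangle $\sigma$ of $K$, the set $u^{-1}(H_\sigma)$ consists of finitely many closed triangles $D$, which we call \emph{sheets}. All sheets are disjoint, and $v$ maps each affinely onto its $\sigma$.

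Let $M'$ be the complement of the interiors of the sheets. Then $v(M')\subset G$, so $\nabla v$ has rank at most one a.e.\ on $M'$. Let $N$ be the union of the handles of the vertices and edges of $G$. It is a compact PL $3$-manifold.

\step{Step 1 - A good triangulation of the domain.} Triangulate $M'$ by Euclidean triangles so that all its cone points and corners are vertices, and no triangle has two sides on $\partial M'$. Divide each triangle into $n^2$ congruent ones. Move each new interior vertex, independently, to a uniformly random point within distance $c/n$, where $c$ is small and fixed. Join the vertices by geodesic segments. The resulting triangles $\Delta$ are flat, with sides comparable to $1/n$ and angles bounded below. Every interior edge has a random endpoint.

Let $\ell_e(w)$ be the length of the curve $w|_e$. As $p>2$, H\"older's inequality gives, along any ray,
\[
\Bigl(\int_0^r|\nabla w|\,ds\Bigr)^p\le Cr^{p-2}\int_0^r|\nabla w|^p\,s\,ds .
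\]
For each interior edge, condition on the endpoint opposite to a random one and use polar coordinates there. Summing over interior edges, we obtain
\[
\mathbb E\sum_en^{p-2}\ell_e(w)^p\le C\int_{M'}|\nabla w|^p .
\]
Write $\ell_e=\ell_e(v)$, and let $d_e$ be the distance between the values of $v$ at the ends of $e$. Apply the last estimate to $w=v-\tilde v$, where $\tilde v$ is PL and close to $v$ in $W^{1,p}$.

All but $O(n)$ triangles have only interior edges and lie in a region where $\tilde v$ is affine. On these, $\ell_e$ and $d_e$ differ from $|\nabla\tilde v\,e|$ by at most $\ell_e(w)$; here $e$ is regarded as a vector. On the others, $d_e\le\ell_e\le\ell_e(w)+C(\tilde v)/n$ for interior edges, and $d_e=\ell_e\le C/n$ for boundary edges. By a diagonal argument we can therefore choose the triangulations so that
\begin{equation}\label{grid}
\sum_\Delta\sum_{e\subset\Delta}n^p\int_\Delta\Bigl(\bigl|\ell_e-|\nabla v\,e|\bigr|^p+\bigl|d_e-|\nabla v\,e|\bigr|^p\Bigr)\longrightarrow0\quad\text{as }n\to\infty .
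\end{equation}
In particular $\max\ell_e\to0$. Fix a large $n$, such that $\max\ell_e<\eta$ and $u$ oscillates by less than $\eta$ on each $\Delta$. Let $X$ be the union of the edges and $V$ the set of vertices.

\step{Step 2 - Levels and a first embedding.} Let $\delta$ be small; from now on $o(1)$ refers to $\delta\to0$ with $n$ fixed. Divide each edge of $G$ into equal \emph{segments} of length $(1+o(1))\delta$. In each segment choose, independently and uniformly at random, a point $c$, which we call a \emph{level}. Almost surely $v^{-1}(c)\cap X$ is finite, misses $V$, and consists of points where $v|_X$ has a nonzero derivative. This is the analogue of the arrival grids of \cite{DPP,BCHK}.

Let $N_e(c)$ be the number of preimages of $c$ on the edge $e$. The integral of $N_e$ over $G$ is $\ell_e$. The set where $N_e$ is odd has length at least $d_e$, because up to a null set it is a $1$-chain modulo $2$ bounded by the endpoints of $v|_e$. Riemann sums of an integrable function with independent uniform tags converge in probability to its integral. So we can choose the levels such that, for all $e$,
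\begin{equation}\label{count}
\delta\sum_cN_e(c)\le\ell_e+o(1),\qquad\delta\,\#\{c:N_e(c)\text{ is odd}\}\ge d_e-o(1).
\end{equation}

For every $\eps'>0$ there is a PL embedding $f:M\to\R^3$ such that
\begin{equation}\label{first}
\begin{gathered}
f=(v,\nu_D)\in\sigma\times\sigma^*\ \text{ on each sheet }D,\qquad f(M'\setminus\partial M')\subset\inte N,\\
|\Phi\circ f-v|<\eps'\ \text{ on }X,\qquad|f-u|\le C\eta\ \text{ on }M,
\end{gathered}
\end{equation}
where $\nu_D$ is a constant interior point of $\sigma^*$. To see this, start with a very accurate embedding given by $u\in\cN(\cC)$. Its exceptional discs are mapped close to $G$, and so away from the handles $H_\sigma$. Near $H_\sigma$ use the coordinates $(\mu,\nu)$, letting $\mu$ range over the plane of $\sigma$. Apply Lemma \ref{lem:flat} with $Q=\sigma$, with $a$ and $b_j$ close to $1$, and with a short interval $I\subset\sigma^*$. Then move all exceptional discs, old and new, off $X$. The second property in \eqref{first} holds because points close to $K$ and outside the handles $H_\sigma$ lie in $\inte N$.

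\step{Step 3 - Removing zigzags.} Fix a level $c$ on an edge $a$ of $G$. Let $t$ be arc length on $a$, measured from $c$; we also regard it as a function on $H_a=a\times a^*$. Let $x_1,\dots,x_m$ be the preimages of $c$ in $X$, and let $l_k$ be the linearization of $t\circ v|_X$ at $x_k$. Put $R=2\binom m3+1$. If $\kappa$ is small, and then $\eps'$ is small, the arcs $I_k=\{|l_k|\le6R\kappa\}$ are disjoint,
\[
|t\circ f-l_k|<\kappa/10\ \text{ on }I_k,
\]
and $f$ maps no other point of $X$ into $\{|t|\le5R\kappa\}$. For $1\le i\le R$ define slabs in $H_a$ and subarcs of $I_k$ by
\[
Z_i=\{|t-4i\kappa|\le\tfrac12\kappa\},\quad\widehat Z_i=\{|t-4i\kappa|\le\kappa\},\quad I_k^i=\{|l_k-4i\kappa|\le\tfrac7{10}\kappa\}.
\]
Then $X\cap f^{-1}(Z_i)\subset\bigcup_kI_k^i\subset f^{-1}(\widehat Z_i)$. Along $I_k^i$, the map $f$ passes from one end of $Z_i$ to the other exactly once. All its other visits to $Z_i$ begin and finish at the same end. We may assume general position throughout.

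Say that arcs $I_k^i$ on the boundary of $\Delta$ are \emph{matched in $\Delta$} if they lie in one component of $\Delta\cap f^{-1}(\widehat Z_i)$. We claim that for some $i$ no three arcs are matched in any triangle. Otherwise, by the choice of $R$, the same triangle and the same three indices $k$ occur for two values of $i$. The triangle then contains two disjoint connected polyhedra, each meeting the same three disjoint boundary arcs $I_k$. This is impossible in the plane, since together with the exterior of the triangle they would yield an embedding of $K_{3,3}$. Fix such an $i$ and write $Z=Z_i$.

Each arc now has at most one partner in each adjacent triangle. So the arcs fall into disjoint chains, which we call \emph{tracks}. A track is a path or a cycle. It defines a walk in the dual graph of the triangulation, which is a deformation retract of $M'\setminus V$.

A component $S$ of $f^{-1}(Z)$ meets the arcs of at most one track, and paths in $S$ move back and forth along that track. Hence every loop in $S$ is homotopic in $M'\setminus V$ to a multiple of the track if the track is a cycle, and is null-homotopic otherwise. Any two loops in $S$ thus have intersection number zero, so $S$ is planar. Also, $S$ contains at most two of the segments of $f^{-1}(Z)\cap\partial M'$, because these occur only at the ends of tracks. Their number is even, since the part of $S$ mapped to one end of $Z$ is a compact $1$-manifold.

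We can therefore change $f$ on $f^{-1}(Z)$ according to Lemma \ref{lem:fill}. Call the middle disc of $Z$ the \emph{wall} of the level $c$. Its preimage now has at most one curve $\gamma_S$ in each $S$. Call a closed curve \emph{trivial} if it bounds a disc in $M'\setminus V$. We claim that each track carries at most one nontrivial curve, and that this curve is homotopic to the track.

If the track is a path, its closed curves are trivial. There is at most one arc, and it joins the two ends of the track. Suppose that the track is a cycle. A nontrivial simple closed curve on an orientable surface is not a proper power \cite{Ep}, so a nontrivial $\gamma_S$ winds exactly once around the track. It therefore crosses a given arc $I_k^i$ of the track an odd number of times. But $\gamma_S$ separates the parts of $\partial S$ mapped to the two ends of $Z$. So $S$ must contain the unique passage of $I_k^i$ through $Z$. This determines $S$ and proves the claim.

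Carry out this construction for all levels, with $\kappa$ so small that the slabs lie over the interiors of the corresponding segments. The embedding changes only inside handles, so still $|f-u|\le C\eta$. Let $\Gamma_0$ be the system of all nontrivial curves in the preimages of the walls.

Put $\Gamma_0$ in normal position, as follows. As long as an arc in some triangle returns to the side it started from, push an innermost such arc across that side. The side is interior, since each wall meets each component of $\partial M'$ at most once. In the end each curve follows the reduced form of the walk of its track, so it crosses no edge more often than the track does. Let $w_e$ be the resulting number of crossings of $\Gamma_0$ with $e$. The curves of the level $c$ cross $e$ a number of times congruent to $N_e(c)$ modulo $2$. This parity is unaffected by discarding trivial curves and by the isotopy. So \eqref{count} gives
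\begin{equation}\label{weights}
d_e-o(1)\le\delta w_e\le\ell_e+o(1).
\end{equation}
We will use this normal position in Step 5; for the moment $f$ is not reparametrized.

\step{Step 4 - Removing trivial curves.} The disc bounded by a trivial curve $\gamma$ contains no vertex, so each triangle meeting the disc also meets $\gamma$. Its image under $f$ therefore lies within distance $C\eta$ of the wall containing $f(\gamma)$.

The walls cut $N$ into balls of diameter at most $C\eta$, which we call \emph{chambers}. We keep $f$ fixed and move the walls. Take an innermost trivial curve. The image of its disc lies in a chamber. Together with a subdisc of the wall it forms a sphere, which bounds a ball in that chamber. Push the wall across this ball and slightly beyond. This deletes the trivial curve and the closed curves inside the subdisc, and it leaves all other curves unchanged. Repeat until no trivial curve is left.

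The new parts of a wall are parallel copies of discs considered in the first paragraph. So each wall stays in a fixed Euclidean ball of radius $C\eta$, and by convexity so do the balls it sweeps across. Let $\Xi$ be the PL homeomorphism of $N$, fixed on $\partial N$, which undoes these moves. A point either never changes chamber, or its final chamber is adjacent to the last wall that swept across it. Hence $|\Xi-\id|\le C\eta$. Extend $\Xi$ by the identity and put $f_1=\Xi\circ f$. Then $|f_1-u|\le C\eta$, and $f_1=f$ on the sheets. The preimage of the original walls under $f_1$ is a subsystem $\Gamma\subset\Gamma_0$ which contains all the arcs of $\Gamma_0$.

\step{Step 5 - Parametrization.} Define $\Lambda$ on $G$ as follows. It maps a very short interval around the position of each wall increasingly and linearly onto the segment containing that position, and it is locally constant elsewhere. Extend $\Lambda$ by the identity to the other edges of $L$, and then to all simplices by coning from their barycenters. Then $\Lambda$ is a collapse. On $M'$, the map $\Lambda\circ\Phi\circ f_1$ is locally constant outside thin product bands around the curves of $\Gamma$. On each band it is the projection onto the corresponding segment.

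We now widen these bands. Let $\Delta$ have sides $e_1,e_2,e_3$ with crossing numbers $w_1,w_2,w_3$. In normal position, $m_i=(w_j+w_k-w_i)/2$ arcs of $\Gamma_0$ cut off the vertex opposite to $e_i$, where $\{i,j,k\}=\{1,2,3\}$. Divide each edge $e$ into $w_e$ equal parts. Join the first $m_i$ division points on $e_j$, counted from that vertex, to the first $m_i$ on $e_k$. This gives $m_i$ parallel strips, which fill a corner triangle of area $|\Delta|\,m_i^2/(w_jw_k)$. The strips fit together into bands, one for each curve of $\Gamma_0$. Narrow them by a factor $1-o(1)$, so that they become disjoint and miss $V$.

By the normal position and the uniqueness of collars, there is a PL homeomorphism $\psi$ of $M'$ which carries the wide band of each curve of $\Gamma$ onto its thin band, and is affine in the transverse coordinate. It fixes $V$ and preserves each boundary edge. Extend $\psi$ to the sheets by coning, and put
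\[
g=\Lambda\circ\Phi\circ f_1\circ\psi .
\]
As $f_1\circ\psi$ is a PL embedding and $\Phi,\Lambda$ are collapses, $g\in\cS$.

For real numbers $w_1,w_2,w_3\ge0$ satisfying the triangle inequalities, define $m_i$ as above. Let $\theta_i$ be the affine function on $\Delta$ which vanishes at the vertex opposite to $e_i$ and equals $w_j$ and $w_k$ at the other ends of $e_j$ and $e_k$. Put
\[
\mathcal E_\Delta(w)=\sum_{i=1}^3\frac{m_i^2}{w_jw_k}\,|\nabla\theta_i|^p ,
\]
where terms with $m_i=0$ are omitted. By construction,
\[
\int_\Delta|\nabla g|^p\le(1+o(1))\,|\Delta|\,\mathcal E_\Delta(\delta w).
\]
The function $\mathcal E_\Delta$ is $p$-homogeneous. Since $m_i\le\min\{w_j,w_k\}$, it is continuous, uniformly over our shapes of $\Delta$ after scaling to unit size. If $w_i=|Ae_i|$ for a matrix $A$ of rank at most one, then $\mathcal E_\Delta(w)=|A|^p$. Indeed, write $A=a\otimes b$ with $|a|=1$. The corner triangles at the vertices where $b\cdot x$ is extremal fill $\Delta$, and on them $\nabla\theta_i=\pm b$.

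Consequently, for every $\beta>0$ and a.e.\ $x\in\Delta$,
\[
\mathcal E_\Delta(\delta w)\le(1+\beta)|\nabla v(x)|^p+C_\beta\,n^p\sum_{e\subset\Delta}\bigl|\delta w_e-|\nabla v(x)\,e|\bigr|^p .
\]
Integrate this and use \eqref{grid} and \eqref{weights}. Taking $\beta$ small, then $n$ large, and then $\delta$ small, we see that $\int_{M'}|\nabla g|^p$ exceeds $\int_{M'}|\nabla v|^p$ by as little as we wish.

On an edge $e\subset\partial D$, the map $g$ runs monotonically through the segments whose walls lie over $v(e)$. Its speed is at most that of $v$ plus $o(1)$. By (F2), $g\to v$ in $W^{1,p}(\partial D)$ as $\delta\to0$. On $D$ both $g$ and $v$ are cones over their boundary values, with the same center. So $g\to v$ in $W^{1,p}(D)$. This proves the gradient estimate.

Finally, $|g-u|\le C\eta$ on $V$, because $\psi$ fixes $V$ and $\Phi,\Lambda$ preserve the simplices of $L$. On each $\Delta$, the map $g$ oscillates by at most $C\max\ell_e+o(1)\le C\eta$. On a sheet, $g$ and $u$ take values in the same triangle of $K$. Hence $\|g-u\|_\infty\le C\eta$.
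\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:closure}]
The inclusion $\cS\subset\cN$ follows from the Sobolev embedding. Let $y\in\cN\cap W^{1,p}$. Propositions \ref{prop:red} and \ref{prop:app}, with $\eta\to0$, give maps $g_\eta\in\cS$ which converge uniformly to $y$ and satisfy $\limsup\|\nabla g_\eta\|_p\le\|\nabla y\|_p$. By (F2), $y\in\cS$. This proves the version for closed surfaces.

We return to $\omega$. Clearly (3) implies (2), and (2) implies (1) by the compact embedding of $W^{1,p}(\omega)$ into $C(\bar\omega)$. Assume (1). The flow of a smooth vector field transverse to $\partial\omega$ gives diffeomorphisms $\vartheta$ of the plane, $C^1$-close to the identity, with $\vartheta(\bar\omega)\subset\omega$. Since $y\circ\vartheta\to y$ in $W^{1,p}(\omega)$, it suffices to approximate $y$ on a compact connected polygonal domain $P\subset\omega$ whose interior contains $\vartheta(\bar\omega)$.

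By Bing's theorem \cite{Bi}, every topological embedding of $P$ in $\R^3$ is a uniform limit of PL embeddings. Hence so is $y|_P$. A PL embedding $e$ of $P$ extends to a PL embedding $E$ of $P\times[-1,1]$ with $E(\cdot,0)=e$. Let $M$ be the double of $P$, and let $\bar y$ equal $y$ on both copies of $P$. Let $d$ be a PL function on $P$ which is zero on $\partial P$ and positive inside. For small $s>0$, the maps $E(x,\pm s\,d(x))$ on the two copies form a PL embedding of $M$. Thus $\bar y\in\cN\cap W^{1,p}=\cS$. Restricting to one copy, we see that $y|_P$ is a $W^{1,p}$ limit of PL embeddings.

It remains to smooth such an embedding $e$. Campbell, D'Onofrio and V\'itek \cite{CDV} proved that a piecewise affine $W^{1,p}$ homeomorphism between domains of $\R^3$, with Sobolev inverse, is a $W^{1,p}$ limit of diffeomorphisms. Apply this to $E$ on the interior of $P\times[-1,1]$. By Fubini's theorem, almost every slice $E(\cdot,s)$ is a $W^{1,p}$ limit of smooth embeddings of $\inte P$. Moreover $E(\cdot,s)\to e$ in $W^{1,p}$ as $s\to0$. Composing with $\vartheta$ gives (3).

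Finally, the interpolants of a smooth embedding on fine regular triangulations are embeddings and converge to it in $W^{1,\infty}$. This gives the piecewise affine version.
\end{proof}

\end{document}
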